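\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pii}{2\pi\mathrm{i}}

\begin{document}

\title[The KPZ equation and the Airy line ensemble]{The KPZ equation as a quadratic form in the Airy line ensemble, and its two-time distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-time distribution of local random growth is known exactly at zero temperature. Here we treat the KPZ equation at finite times. We prove that for every $t>0$ the whole narrow wedge profile is the logarithm of a Gaussian quadratic form in a random operator. The eigenvalues of the operator are exactly the exponentiated Airy line ensemble, and its eigenvectors solve an explicit linear equation. This extends the one-point identity of Borodin and Gorin to the full process. It gives exact expressions for the two-time law, and for the one-point law with arbitrary initial data. It also couples the profile to the Airy process plus a single random constant, with an error smaller than every power of $t$, and it identifies the first correction to Johansson's two-time limit.
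\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction}
The subject of this paper is the joint law of the KPZ equation at two times, neither of which has to be large. Let $Z$ solve the stochastic heat equation
\begin{equation}\label{SHE}
\partial_tZ=\tfrac12\partial_x^2Z+Z\dot W,\qquad Z(0,\cdot)=\delta_0,
\end{equation}
where $\dot W$ is space-time white noise. Then $\log Z$ is the narrow wedge solution of the KPZ equation, which describes growth in the curved geometry.

We first recall the situation at zero temperature. Let $\fA_1>\fA_2>\dots$ be the parabolic Airy line ensemble, \cite{CH1}, so that $\fA_1(s)+s^2$ is the Airy$_2$ process, and let $\fA'$ be an independent copy. Fix $0<\tau_1<\tau_2$ and $\eta_1,\eta_2\in\bbR$. Put $\tau=\tau_2-\tau_1$, $s_i=\eta_i\tau_i^{2/3}$ and
\begin{equation}\label{fg}
f_i(s)=\tau_1^{1/3}\fA_i(\tau_1^{-2/3}s),\qquad g_j(s)=\tau^{1/3}\fA'_j(\tau^{-2/3}(s_2-s)).
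\end{equation}
By \cite{DOV} and \cite{DV}, the heights in geometric last-passage percolation at two times converge, after rescaling, to
\begin{equation}\label{H}
H_1=f_1(s_1),\qquad H_2=\max_{s\in\bbR}\,(f_1(s)+g_1(s)).
\end{equation}
Johansson computed the limit law in \cite{Jo1}. In his notation,
\begin{equation}\label{Ftt}
\bbP[H_1\le\tau_1^{1/3}\xi_1,\ H_2\le\tau_2^{1/3}\xi_2]=F_{tt}(\xi_1,\eta_1;\xi_2,\eta_2;\alpha),\qquad\alpha=(\tau_1/\tau)^{1/3}.
\end{equation}
The asymptotics of $F_{tt}$ for small and large $\alpha$ were found in \cite{Jo2}, which is the starting point of this work. For more times see \cite{BL}, \cite{JR}, \cite{Liu}.

For (\ref{SHE}) much less is known. The one-point law was found in \cite{ACQ}, \cite{SS}. Borodin and Gorin, \cite{BG}, observed that it can be written
\begin{equation}\label{BG}
\bbE\,e^{-uZ(t,0)}=\bbE\prod_{i\ge1}\frac1{1+ue^{-t/24}e^{\gamma\fA_i(0)}},\qquad\gamma=(t/2)^{1/3}.
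\end{equation}
Gorin and Sodin, \cite{GS}, deduced that $Z(t,0)$ is the limit in law of a diagonal entry of a high power of a Wigner matrix. The link (\ref{BG}) to free fermions has been much studied, see for example \cite{IMS}, but we know of no version of it for several points. The replica computations for two points, \cite{PS}, and for two times, \cite{Do}, \cite{dNLD}, are not rigorous and aim at large times. Formulas for two points at equal times in discrete models are given in \cite{NZ}, \cite{Di}, and the exponents of the two-time correlation of (\ref{SHE}) are determined in \cite{CGH}. Convergence in distribution to the zero temperature objects is the subject of \cite{QS}, \cite{Vi}, \cite{Wu}, \cite{AH}. The recent paper \cite{DS} treats the Airy and KPZ sheets in parallel, each through its own line ensemble.

We will show that (\ref{BG}) is the one-point marginal of an identity for the whole process. For every $t>0$,
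\begin{equation}\label{intro}
Z(t,x)\overset{d}{=}e^{-t/24}\sum_{i\ge1}e^{\gamma\fA_i(x/2\gamma^2)}|v_i(x)|^2\qquad\text{as processes in }x,
\end{equation}
see Theorem \ref{ThmMain}. For each $x$ the $v_i(x)$ are independent standard complex Gaussians. As $x$ varies they are rotated into each other, at rates given explicitly by the gaps between the Airy lines. From (\ref{intro}) we obtain the exact two-time law at all times, Theorem \ref{ThmTwo}. For large times we obtain couplings with $\fA_1$ and with $(H_1,H_2)$ which are accurate to $o(1)$ in the \emph{unscaled} height, Theorems \ref{ThmCoupling} and \ref{ThmAsym}.

The proof rests on a Brownian motion on triangular matrices. Its singular values are exactly non-intersecting Brownian motions, while the length of the image of a Gaussian vector approximates the O'Connell--Yor polymer, \cite{OY}. Several ingredients have a history. The equation for the eigenvectors goes back to \cite{NRW}, and its moments are the analogue of the eigenvector moment flow of \cite{BY}. Bougerol, \cite{Bo}, obtained exponential functionals of Brownian motion from symmetric spaces of high dimension, and matrix versions of the polymer appear in \cite{OC}. To control the infinite system we use the forward-backward martingale decomposition of \cite{LZ}.

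\bigskip
\noindent{\bf Notation}. We write $p(t,x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. A standard complex Gaussian has $\bbE|v|^2=1$. A Hermitian Brownian motion has independent standard real Brownian motions on the diagonal and standard complex ones above it. The norm in $\ell^2$ is $\|\cdot\|$, and $e_1,e_2,\dots$ is the usual basis.

\subsection{Results for one time}
Fix $t>0$, let $\gamma=(t/2)^{1/3}$ and put
\begin{equation}\label{lambda}
\lambda_i(x)=\gamma\fA_i(x/2\gamma^2).
\end{equation}
These lines have diffusion coefficient one. Define $\sigma_{ii}=0$ and
\begin{equation}\label{sigma}
\sigma_{ij}(x)=\frac1{2\sinh\frac12(\lambda_i(x)-\lambda_j(x))}\quad(i\ne j),\qquad q_i(x)=\sum_j\sigma_{ij}(x)^2.
\end{equation}
Let $G$ be an infinite Hermitian Brownian motion, independent of $\fA$. For $x\ge0$ we consider the It\^o equations
\begin{equation}\label{flow}
dU_i=\sum_j\sigma_{ij}U_j\,dG_{ij}-\tfrac12q_iU_i\,dx,\qquad U_i(0)=e_i,
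\end{equation}
for the rows $U_i(x)\in\ell^2$ of a matrix $U(x)$. For $x\le0$ we use the same equations in the variable $|x|$, with an independent copy of $G$. To give a meaning to (\ref{flow}), let $U^N_1,\dots,U^N_N$ solve the finite system in which $i,j\le N$, but $q_i$ is still the full sum (\ref{sigma}).

\begin{lemma}\label{LemU}
Almost surely $\sum_i\max_{|x|\le L}e^{\lambda_i(x)}<\infty$ for every $L$, so the $q_i$ are finite and continuous. For each $x$ and $i$, $U_i^N(x)$ converges in $L^2(\Omega;\ell^2)$ as $N\to\infty$. The limits $U_i(x)$, $i\ge1$, are almost surely orthonormal.
\end{lemma}

The Lemma is proved in section \ref{secLem}. We always take versions that are jointly measurable in $x$. Let $v=(v_1,v_2,\dots)$ be independent standard complex Gaussians, independent of everything else, and let $v_i(x)=\sum_kU_{ik}(x)v_k$. Define
\begin{align}
\sA_t(x)&=e^{-t/24}\,U(x)^*\diag(e^{\lambda_i(x)})\,U(x),\label{A}\\
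\sZ_t(x)&=\langle v,\sA_t(x)v\rangle=e^{-t/24}\sum_{i\ge1}e^{\lambda_i(x)}|v_i(x)|^2.\label{Z}
\end{align}
Thus $\sA_t(x)$ is a positive trace class operator with non-zero eigenvalues $e^{\lambda_i(x)-t/24}$. Our main result, proved in section \ref{secMain}, is the following.

\begin{theorem}\label{ThmMain}
For every $t>0$, the processes $Z(t,\cdot)$ and $\sZ_t$ have the same finite-dimensional distributions. If $\nu$ is a positive measure on $\bbR$ with $\int p(t,x)\,\nu(dx)<\infty$, then
\begin{equation}\label{Laplace}
\bbE\exp\Big(-\int Z(t,x)\,\nu(dx)\Big)=\bbE\det\Big(I+\int\sA_t(x)\,\nu(dx)\Big)^{-1}.
\end{equation}
\end{theorem}

In particular $\sZ_t$ has a continuous version, which we use from now on.

\begin{remark}
By time reversal, $\int Z(t,x)\,\nu(dx)$ has the law of the solution at $(t,0)$ with initial data $\nu$. Hence (\ref{Laplace}) gives the one-point law of the KPZ equation for arbitrary initial data. If $\nu$ is a finite sum of point masses, we get the multi-point law. For one point mass we recover (\ref{BG}), which is not used in the proof.
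\end{remark}

For large $t$ the top line is far from the others, and the rotation of $v_1$ almost stops. The next theorem is proved in section \ref{secTwo}. The same $\fA$ and $v$ are used for all $t$.

\begin{theorem}\label{ThmCoupling}
For all $R>0$ and $k>0$,
\begin{equation}\label{coupling}
t^k\sup_{|s|\le R}\Big|\log\sZ_t(2\gamma^2s)+\frac t{24}-\gamma\fA_1(s)-\log|v_1|^2\Big|\to0
\end{equation}
in probability as $t\to\infty$.
\end{theorem}

\subsection{Results for two times}
Let $\sZ'$ be built from an independent copy $(\fA',G',v')$ of $(\fA,G,v)$. For $0<t_1<t_2$ and $x_1,x_2\in\bbR$, put
\begin{equation}\label{Y}
Y_1=\sZ_{t_1}(x_1),\qquad Y_2=\int_\bbR\sZ_{t_1}(x)\,\sZ'_{t_2-t_1}(x_2-x)\,dx.
\end{equation}

\begin{theorem}\label{ThmTwo}
The pair $(Z(t_1,x_1),Z(t_2,x_2))$ has the same law as $(Y_1,Y_2)$. For $u_1,u_2\ge0$,
\begin{equation}\label{twotime}
\bbE\,e^{-u_1Z(t_1,x_1)-u_2Z(t_2,x_2)}=\bbE\det\Big(I+u_1\sA_{t_1}(x_1)+u_2\int_\bbR\sA_{t_1}(x)\,\sZ'_{t_2-t_1}(x_2-x)\,dx\Big)^{-1}.
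\end{equation}
\end{theorem}

So the two Airy line ensembles that define $F_{tt}$ through (\ref{H}) also give the two-time law at finite times. We can therefore compare the two laws on one probability space. Let
\begin{equation}\label{scaling}
t_i=\tau_iT,\qquad\Gamma=(T/2)^{1/3},\qquad x_i=2\Gamma^2s_i.
\end{equation}
Put $E_1=|v_1|^2$ and $E_2=|v_1'|^2$. These are independent standard exponential variables. Let
\begin{equation}\label{J}
J=\int_{-\infty}^\infty e^{-\sqrt2\,\mathcal R(x)}\,dx,
\end{equation}
where $\mathcal R(x)$ and $\mathcal R(-x)$, $x\ge0$, are independent three-dimensional Bessel processes started at $0$.

\begin{theorem}\label{ThmAsym}
Define $\Delta_1,\Delta_2$ by $\log Y_i=-t_i/24+\Gamma H_i+\Delta_i$. Then, as $T\to\infty$,
\begin{equation}\label{asym}
(H_1,H_2,\Delta_1,\Delta_2)\to\big(H_1,\,H_2,\,\log E_1,\,\log E_1+\log E_2+\log J\big)
\end{equation}
in distribution, where $(H_1,H_2)$, $E_1$, $E_2$ and $J$ are independent.
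\end{theorem}

Both theorems are proved in section \ref{secTwo}. By (\ref{Ftt}), the rescaled heights are coupled to a pair with distribution $F_{tt}$ with an error of order $T^{-1/3}$. The limit law of the rescaled error does not depend on $\alpha$, $\eta_1$ or $\eta_2$.

\begin{remark}
The right side of (\ref{twotime}) is an expectation over Airy line ensembles and independent Gaussian noise. We have not reduced it to a contour integral like the one for $F_{tt}$, and we do not treat three or more times.
\end{remark}

\subsection{Results that we use}\label{secKnown}
\subsubsection*{The polymer}
Let $B_m$ be independent standard Brownian motions, and let
\begin{equation}\label{OY}
d\mathcal Z_m=\mathcal Z_{m-1}\,dy+\mathcal Z_m\,dB_m,\qquad\mathcal Z_m(0)=1(m=1),\qquad\mathcal Z_0=0.
\end{equation}
This is $e^{-y/2}$ times the O'Connell--Yor partition function. Put $y_n=\sqrt{nt}$ and $C_n(x)=(e\sqrt{t/n})^ne^{x\sqrt{n/t}}$. By \cite{Ni}, see also \cite[Section 3]{CH2},
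\begin{equation}\label{Nica}
\mathcal Z_n(y_n+x)/C_n(x)\to Z(t,x)
\end{equation}
in finite-dimensional distributions. Since $\bbE\mathcal Z_n(y)=y^{n-1}/(n-1)!$, Stirling's formula shows that the mean of the left side tends to $p(t,x)$, locally uniformly.

\subsubsection*{Hermitian matrices}
Let $H$ be a $d\times d$ Hermitian Brownian motion. For $a\in\bbR^d$, let $\mu^a(y)$ be the vector of decreasingly ordered eigenvalues of $H(y)+y\diag(a)$. Put
\[
h_a(\mu)=\int_{U(d)}e^{\operatorname{tr}(\diag(a)V^*\diag(\mu)V)}\,dV.
\]
By the Cameron--Martin formula, the law of $\mu^a$ on $[0,Y]$ has density $h_a(\mu(Y))e^{-Y|a|^2/2}$ with respect to the law of $\mu^0$. In particular, $\mu^a$ has the Brownian Gibbs property. It is a determinantal process, see \cite{Ka}, with kernel
\begin{equation}\label{kernel}
-1(y>y')p(y-y',u-u')+\frac1{(\pii)^2}\int dz\oint dw\,\frac{e^{yz^2/2-uz}}{e^{y'w^2/2-u'w}}\prod_{k=1}^d\frac{z-a_k}{w-a_k}\,\frac1{z-w}.
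\end{equation}
Here $w$ encircles the $a_k$, and $z$ runs upwards on a vertical line to the right of the $w$-contour.

\subsubsection*{Positive matrices}
Let $a^\circ_k=k-d-\frac12$. If $dA=A^{1/2}\,dH\,A^{1/2}$ and $A(0)=I$, then $A$ is Brownian motion on $GL_d(\mathbb C)/U(d)$, times $e^{-yd/2}$. The logarithms of its eigenvalues have the law of $\mu^{a^\circ}$, see \cite{JO}. Next, write a positive matrix as $A=M^*M$, with $M$ lower triangular with positive diagonal, and let $\pi_a(A)=\prod_kM_{kk}^{2(a_k-a_k^\circ)}$. If $A$ has eigenvalues $e^{\mu_k}$, the Gelfand--Naimark formula, \cite{GN}, says that
\begin{equation}\label{GN}
\int_{U(d)}\pi_a(V^*AV)\,dV=h_a(\mu)/h_{a^\circ}(\mu).
\end{equation}

\subsubsection*{The Airy line ensemble}
The lines (\ref{lambda}) are determinantal with kernel
\begin{equation}\label{Airykernel}
-1(x>x')p(x-x',r-r')+\frac1{(\pii)^2}\int d\zeta\int d\omega\,\frac{e^{t\zeta^3/6+x\zeta^2/2-r\zeta}}{e^{t\omega^3/6+x'\omega^2/2-r'\omega}}\,\frac1{\zeta-\omega},
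\end{equation}
with the usual Airy contours, $\zeta$ to the right of $\omega$. The lines $\bar\lambda_i(x)=\lambda_i(x)+x^2/2t$ form a stationary process. Their density $\rho$ satisfies $\rho(r)\le C_t(1+|r|)^{1/2}$, and their two-point function is at most $\rho(r)\rho(r')$. The Laplace transform of the Airy density gives
\begin{equation}\label{mean}
\bbE\sum_ie^{\lambda_i(x)}=e^{t/24}p(t,x).
\end{equation}
We use three facts from \cite[Sections 3 and 4]{CH1}.
\begin{itemize}
\item[(i)] If line ensembles with the Brownian Gibbs property converge to $\lambda$ in finite-dimensional distributions, then they converge in distribution for the topology of locally uniform convergence of each line.
\item[(ii)] Let $\kappa=\gamma d^{1/6}$. The eigenvalues of the stationary Hermitian Ornstein--Uhlenbeck process $e^{-x/2\kappa^2}H(\kappa^2e^{x/\kappa^2})$, minus $2\kappa\sqrt d$, converge to $\bar\lambda$ in the same sense as $d\to\infty$.
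\item[(iii)] On a compact interval, the increments of $\fA_1$ are absolutely continuous with respect to Brownian motion of variance $2$.
\end{itemize}

\subsubsection*{The stochastic heat equation}
For $t_1<t_2$ we have, see \cite{AKQ},
\begin{equation}\label{CK}
Z(t_2,x_2)=\int_\bbR Z(t_1,x)Z'(x_2-x)\,dx,
\end{equation}
where $Z'$ is independent of $Z(t_1,\cdot)$ and has the law of $Z(t_2-t_1,\cdot)$. Finally, let $\mathfrak h_t(z)=t^{-1/3}\log Z(t,t^{2/3}z)+z^2/2$. By \cite[Theorem 1.3]{CGH} there are $c,r_0>0$ such that
\begin{equation}\label{CGH}
\bbP\Big[\sup_{z_0\le z\le z_0+\epsilon}|\mathfrak h_t(z)-\mathfrak h_t(z_0)|\ge r\epsilon^{1/2}\Big]\le e^{-cr^{9/8}}
\end{equation}
for $t\ge2$, $0<\epsilon\le1$, $r\ge r_0$ and $z_0\in\bbR$. This bound is needed only for the supremum in (\ref{coupling}).

\section{Proof of the representation}\label{secMain}
Given $a\in\bbR^d$ and a Hermitian Brownian motion $H$, let $X$ be the lower triangular matrix with entries
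\[
X_{kl}=H_{kl}\quad(k>l),\qquad X_{kk}=\tfrac12(H_{kk}+a_ky)+\tfrac18y.
\]
Define $M$ and $A$ by
\begin{equation}\label{M}
dM=dX\,M,\qquad M(0)=I,\qquad A=M^*M.
\end{equation}
Then $M$ is lower triangular and $M_{kk}^2=\exp(H_{kk}+a_ky)$. The matrix $dX^*dX$ is diagonal with entries $(\frac14+d-k)\,dy$, so It\^o's formula gives
\begin{equation}\label{dA}
dA=M^*\big(dH+\diag(a_k+\tfrac12+d-k)\,dy\big)M.
\end{equation}
The drift vanishes exactly when $a=a^\circ$. Let $v\in\mathbb C^d$ be a standard Gaussian vector, independent of $H$. We will describe $\langle v,A(y)v\rangle$ in two ways.

The first description uses a particular drift. Let $d=nK$ and
\begin{equation}\label{drift}
a_{(m-1)K+l}=l-K-\tfrac12,\qquad1\le m\le n,\quad1\le l\le K.
\end{equation}

\begin{lemma}\label{LemPolymer}
Assume (\ref{drift}) and fix $n$. As $K\to\infty$, the process $K^{-n}\langle v,A(y)v\rangle$ converges in distribution to $\mathcal Z_n(y)$, uniformly on compact sets of $y\ge0$. Its mean converges to $\bbE\mathcal Z_n(y)$, locally uniformly.
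\end{lemma}

The second description is spectral. Any finite family of continuous, strictly ordered lines on an interval around $0$ defines coefficients by (\ref{sigma}), and hence a finite system (\ref{flow}). We call its solution the \emph{flow} of the lines. It depends only on their differences. The matrix $d\Xi=(\sigma_{ij}dG_{ij})$ is skew-Hermitian, and (\ref{flow}) is the Stratonovich equation $dU=\circ\,d\Xi\,U$. Hence the flow is unitary.

\begin{lemma}\label{LemSpectral}
Let $a\in\bbR^d$ and $y_0>L>0$. The logarithms of the eigenvalues of $A$ have the law of $\mu^a$. The process $\langle v,A(y_0+x)v\rangle$, $|x|\le L$, has the same law as
\[
\sum_{i=1}^de^{\mu_i^a(y_0+x)}\,|(U(x)v)_i|^2.
\]
Here $U$ is the flow of the lines $\mu^a_i(y_0+\cdot)$, and $\mu^a$, $G$ and $v$ are independent.
\end{lemma}

With the drift (\ref{drift}) and $K=K_n$, define
\begin{equation}\label{lambdan}
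\lambda_i^{(n)}(x)=\mu_i^a(y_n+x)-n\log K_n-\log C_n(x)+\frac t{24},\qquad1\le i\le nK_n.
\end{equation}
For larger $i$ we set $e^{\lambda_i^{(n)}}=0$.

\begin{lemma}\label{LemEdge}
If $K_n$ grows sufficiently fast, then $\lambda^{(n)}$ converges in distribution to $\lambda$, with locally uniform convergence of each line. Moreover, $\bbE\sum_ie^{\lambda_i^{(n)}(x)}\to e^{t/24}p(t,x)$ locally uniformly.
\end{lemma}

The last Lemma says that the flow depends continuously on the lines.

\begin{lemma}\label{LemStable}
Let $\lambda^{(n)}$ be any random families of $d_n$ continuous, strictly ordered lines on $[-L,L]$, where $d_n\to\infty$. Suppose that they are defined together with $\lambda$, independently of $G$, that almost surely $\lambda_i^{(n)}\to\lambda_i$ uniformly for each $i$, and that
\begin{equation}\label{L1}
\bbE\int_{-L}^L\sum_i\big|e^{\lambda_i^{(n)}(x)}-e^{\lambda_i(x)}\big|\,dx\to0.
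\end{equation}
Let $U^{(n)}$ be the flow of $\lambda^{(n)}$, driven by $G$. Then $\bbE\|U^{(n)}_i(x)-U_i(x)\|^2\to0$ for all $i$ and $|x|\le L$.
\end{lemma}

The four Lemmas are proved in section \ref{secLem}.

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $A$ be given by (\ref{M}) and (\ref{drift}) with $K=K_n$, and put
\[
Z_n(x)=\frac{\langle v,A(y_n+x)v\rangle}{K_n^n\,C_n(x)}.
\]
By Lemma \ref{LemPolymer}, we can take $K_n$ so large that the laws of $Z_n$ and $\mathcal Z_n(y_n+\cdot)/C_n$ on $C[-y_n/2,y_n/2]$ are within Prokhorov distance $1/n$. Increasing $K_n$, we may assume that Lemma \ref{LemEdge} also holds. By (\ref{Nica}), $Z_n\to Z(t,\cdot)$ in finite-dimensional distributions.

Fix $L$. By Lemma \ref{LemEdge} and Skorokhod's theorem, we can realize the lines (\ref{lambdan}) so that $\lambda_i^{(n)}\to\lambda_i$ almost surely, uniformly on $[-L,L]$. By Lemma \ref{LemEdge} and (\ref{mean}), the expectation of $\sum_ie^{\lambda_i^{(n)}(x)}$ converges to that of $\sum_ie^{\lambda_i(x)}$. Scheff\'e's lemma then gives
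\begin{equation}\label{Scheffe}
\bbE\sum_i\big|e^{\lambda_i^{(n)}(x)}-e^{\lambda_i(x)}\big|\to0
\end{equation}
for each $x$, and (\ref{L1}) follows by bounded convergence.

Take $G$ and $v$ independent of all the lines, and let $v^{(n)}_i(x)=\sum_kU^{(n)}_{ik}(x)v_k$. By Lemma \ref{LemSpectral}, $Z_n$ has the same law on $[-L,L]$ as
\[
\tilde Z_n(x)=e^{-t/24}\sum_ie^{\lambda_i^{(n)}(x)}|v_i^{(n)}(x)|^2.
\]
Given the lines, $v_i^{(n)}(x)$ and $v_i(x)$ have second moment one. By the Cauchy--Schwarz inequality,
\[
e^{t/24}\,\bbE|\tilde Z_n(x)-\sZ_t(x)|\le\bbE\sum_i\big|e^{\lambda_i^{(n)}(x)}-e^{\lambda_i(x)}\big|+2\,\bbE\sum_ie^{\lambda_i(x)}\,\|U_i^{(n)}(x)-U_i(x)\|.
\]
The first term tends to zero by (\ref{Scheffe}). The norms in the second term are at most $2$, so it tends to zero by Lemma \ref{LemStable}, (\ref{mean}) and dominated convergence. Hence $Z_n$ converges in finite-dimensional distributions both to $Z(t,\cdot)$ and to $\sZ_t$. This proves the first statement.

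By (\ref{mean}), the positive operator $\mathsf B=\int\sA_t\,d\nu$ has mean trace $\int p(t,x)\,\nu(dx)<\infty$. It is independent of $v$, and $\int\sZ_t\,d\nu=\langle v,\mathsf Bv\rangle$. If we diagonalize $\mathsf B$, the Gaussian integral over $v$ gives $\det(I+\mathsf B)^{-1}$. This proves (\ref{Laplace}).
\end{proof}

\section{Proof of the two-time results and the couplings}\label{secTwo}

\begin{proof}[Proof of Theorem \ref{ThmTwo}]
Apply Theorem \ref{ThmMain} to the two independent factors in (\ref{CK}). This gives the first statement. Next, condition on $\sZ'$ and use (\ref{Laplace}) with
\[
\nu(dx)=u_1\delta_{x_1}(dx)+u_2\sZ'_{t_2-t_1}(x_2-x)\,dx.
\]
The integral $\int p(t_1,x)\,\nu(dx)$ has finite mean, so it is almost surely finite. We obtain (\ref{twotime}).
\end{proof}

For the asymptotic results we need two more Lemmas, also proved in section \ref{secLem}.

\begin{lemma}\label{LemTop}
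For each $R>0$ there are positive finite random variables $C$ and $\delta$, depending only on $\fA$ and $R$, such that
\[
\bbE\Big[\,\big|e^{t/24-\lambda_1(x)}\sZ_t(x)-|v_1|^2\big|\ \Big|\ \fA\Big]\le C\gamma e^{-\gamma\delta/2}
\]
whenever $\gamma\ge1$ and $|x|\le2\gamma^2R$.
\end{lemma}

\begin{lemma}\label{LemBessel}
For $R>0$ let $H^R=\max_{|s|\le R}(f_1+g_1)$ and
\[
J_T^R=2\Gamma^2\int_{-R}^Re^{\Gamma(f_1(s)+g_1(s)-H^R)}\,ds.
\]
If $\varphi$ is a bounded function of $(\fA,\fA')$ and $\chi$ is bounded and continuous, then $\bbE[\varphi\,\chi(J_T^R)]\to\bbE\varphi\;\bbE\chi(J)$ as $T\to\infty$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThmCoupling}]
Let $D_t(s)$ be the expression inside the absolute value in (\ref{coupling}). Take $m>3k+3$, and a grid in $[-R,R]$ with mesh of order $t^{-m}$. Condition on $\fA$ and use Lemma \ref{LemTop}, Markov's inequality and a union bound. With probability tending to one,
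\[
|v_1|^2\,|e^{D_t(s)}-1|\le t^{-m}
\]
at all grid points.

By Theorem \ref{ThmMain} and (\ref{CGH}) with $r=t^{1/3}$, with probability tending to one the oscillation of $\log\sZ_t(2\gamma^2s)$ is $O(t^{1-m/2})$ on every grid interval. By (iii), $\fA_1$ is almost surely H\"older continuous of order $1/3$ on $[-R,R]$. So the oscillation of $\gamma\fA_1$ on a grid interval is $O(t^{(1-m)/3})$. All three errors are $o(t^{-k})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmAsym}]
With the scaling (\ref{scaling}), the lines that define $\sZ_{t_1}(2\Gamma^2s)$ are $\Gamma f_i(s)$. Those that define $\sZ'_{t_2-t_1}(x_2-2\Gamma^2s)$ are $\Gamma g_j(s)$. Lemma \ref{LemTop} shows that $\Delta_1\to\log E_1$ in probability. By (\ref{Y}),
\[
e^{\Delta_2}=2\Gamma^2\int_\bbR Q_T(s)\,ds,\qquad Q_T(s)=e^{t_2/24-\Gamma H_2}\,\sZ_{t_1}(2\Gamma^2s)\,\sZ'_{t_2-t_1}(x_2-2\Gamma^2s).
\]
Let $\Omega_R$ be the event that $f_1+g_1\le H_2-1$ outside $[-R,R]$. Since $f_1+g_1\to-\infty$ as $|s|\to\infty$, see \cite{CH1}, $\bbP[\Omega_R]\to1$ as $R\to\infty$. On $\Omega_R$ we have $H^R=H_2$, and for $\Gamma\ge1$,
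\begin{align*}
\bbE\Big[\int_{|s|>R}Q_T\,ds\ \Big|\ \fA,\fA'\Big]&=\int_{|s|>R}\sum_{i,j}e^{\Gamma(f_i+g_j-H_2)}\,ds\\
&\le e^{-(\Gamma-1)}\int_\bbR\sum_{i,j}e^{f_i+g_j-H_2}\,ds.
\end{align*}
The last integral is almost surely finite by (\ref{mean}). For $|s|\le R$, apply Lemma \ref{LemTop} to both factors of $Q_T$, which are conditionally independent. We find that
\[
\bbE\Big[\,\big|Q_T(s)-E_1E_2\,e^{\Gamma(f_1(s)+g_1(s)-H_2)}\big|\ \Big|\ \fA,\fA'\Big]
\]
is exponentially small in $\Gamma$, uniformly in $s$. Hence $e^{\Delta_2}-E_1E_2J_T^R\to0$ in probability on $\Omega_R$.

The variables $E_1,E_2$ are independent of $(\fA,\fA')$, and $0<J<\infty$ almost surely. So (\ref{asym}) follows from Lemma \ref{LemBessel}, if we first let $T\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Proof of some Lemmas}\label{secLem}
We begin with the flow. By symmetry it is enough to consider $x\ge0$. Fix a finite or infinite family of lines for which the $q_i$ are continuous, and let $\bbE_G$ be the expectation over $G$. For $i\le N$, let $m_i^N(x)=\bbE_G\|U_i^N(x)\|^2$.

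\begin{lemma}\label{LemTrunc}
Consider the Markov chain started at $i$ which, at time $s$, jumps from $j$ to $k$ at rate $\sigma_{jk}(x-s)^2$. Then $m_i^N(x)$ is the probability that it stays in $\{1,\dots,N\}$ for $0\le s\le x$. For $i\le N\le N'$,
\begin{equation}\label{trunc}
\bbE_G\|U_i^{N'}(x)-U_i^N(x)\|^2=m_i^{N'}(x)-m_i^N(x).
\end{equation}
\end{lemma}

\begin{proof}
It\^o's formula gives
\[
\frac d{dx}m_i^N=\sum_{j\le N}\sigma_{ij}^2m_j^N-q_im_i^N,\qquad m_i^N(0)=1.
\]
This is the equation for the survival probability, obtained by conditioning on the first step. Next, condition the equations for $U_i^{N'}$, $i\le N$, on the Brownian motions $G_{jk}$ with $j,k\le N$. The integrals against $G_{ij}$ with $j>N$ disappear, and what remains is the system for $U^N$. So $U_i^N$ is the conditional expectation of $U_i^{N'}$, and (\ref{trunc}) follows by orthogonality.
\end{proof}

The next Lemma says that in the Airy line ensemble the chain does not explode.

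\begin{lemma}\label{LemAiry}
For the lines (\ref{lambda}) we have $\bbE\sum_i\max_{|x|\le L}e^{\lambda_i(x)}<\infty$ for every $L$. For each $i$ and $x$, $m_i^N(x)\to1$ almost surely as $N\to\infty$.
\end{lemma}

\begin{proof}
The lines $\bar\lambda_i$ have the same differences as the $\lambda_i$. Their law is invariant under translation and reflection of $x$. Fix an integer $P$, and a function $f$ which is bounded together with its first two derivatives. Let $c_{ij}=c_{ji}\ge0$, $i,j\le P$, be bounded continuous functions of the positions of the top $P$ lines. Given the lines, let $I^i$ be the chain on $\{1,\dots,P\}$ with jump rates $c_{jk}$, started at $i$. We claim that
\begin{equation}\label{LZ}
\sum_{i\le P}\bbE\sup_{0\le x\le L}\big|f(\bar\lambda_{I^i(x)}(x))-f(\bar\lambda_i(0))\big|^2\le9L\,\bbE\Big[\sum_{i\le P}f'(\bar\lambda_i)^2+\sum_{i,j\le P}c_{ij}\big(f(\bar\lambda_i)-f(\bar\lambda_j)\big)^2\Big],
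\end{equation}
where the right side is evaluated at $x=0$.

After averaging over the chain, both sides are expectations of bounded continuous functionals of the top $P$ lines. By (ii), it is enough to prove (\ref{LZ}) for the centred Ornstein--Uhlenbeck eigenvalues $\ell_i(x)$. These are reversible and have diffusion coefficient one. Start the chain $I$ from the uniform law. Since the rates are symmetric, $(\ell,I)$ is a stationary reversible Markov process. Put $F_x=f(\ell_{I(x)}(x))$. Let $\mathcal M$ be the martingale part of $F$, and let $\hat{\mathcal M}$ be that of $F_{L-\cdot}$ in the reversed filtration. The two drifts are given by the same function of the state, so they cancel in
\[
2(F_x-F_0)=\mathcal M_x+\hat{\mathcal M}_{L-x}-\hat{\mathcal M}_L,
\]
which holds except at jump times. Doob's inequality gives $\bbE\sup_x|F_x-F_0|^2\le9\,\bbE\mathcal M_L^2$. After multiplication by $P$, this is (\ref{LZ}).

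First take $c_{ij}=0$, and let $f$ run through bounded approximations of $e^{r/2}$ with $|f'(r)|\le e^{r/2}$. By Fatou's lemma and (\ref{mean}),
\[
\bbE\sum_i\sup_{0\le x\le L}\big|e^{\bar\lambda_i(x)/2}-e^{\bar\lambda_i(0)/2}\big|^2<\infty.
\]
This proves the first statement. It follows that $\max_{|x|\le L}\bar\lambda_N(x)\to-\infty$ almost surely. It also follows that the $q_i$ are continuous, since for $j>i$
\begin{equation}\label{phi}
\sigma_{ij}^2=\phi(e^{\lambda_j-\lambda_i}),\qquad\phi(r)=\frac r{(1-r)^2},
\end{equation}
and $e^{\lambda_j-\lambda_i}\le e^{\lambda_{i+1}-\lambda_i}<1$.

Now take $c_{ij}=\min(\sigma_{ij}^2,P)$ and $R\ge2$. Choose $f$ with $f=1$ on $[-R,\infty)$, $f=0$ on $(-\infty,-R^2]$ and $|f'(r)|\le C/(|r|\log R)$. The expectation on the right of (\ref{LZ}) is at most
\[
\int f'(r)^2\rho(r)\,dr+\iint\frac{(f(r)-f(r'))^2}{4\sinh^2\frac12(r-r')}\,\rho(r)\rho(r')\,dr\,dr'.
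\]
For $r<r'$ we have $(f(r)-f(r'))^2\le(r'-r)\int_r^{r'}f'(u)^2\,du$. Together with the bound on $\rho$, this shows that the sum is at most
\[
C\int f'(u)^2(1+|u|)\,du\le\frac{C'}{\log R},
\]
with constants independent of $P$ and $R$.

Suppose that $\bar\lambda_i(0)\ge-R$ and $\max_{[0,L]}\bar\lambda_{N+1}\le-R^2$. If the chain leaves $\{1,\dots,N\}$, then $f$ drops from $1$ to $0$ along it. As $P\to\infty$, the rates out of the states $1,\dots,N$ converge in $\ell^1$, uniformly on $[0,L]$, to the $\sigma_{jk}^2$. Hence (\ref{LZ}), Lemma \ref{LemTrunc} and reflection invariance give
\[
\bbE[1-m_i^N(L)]\le\bbP[\bar\lambda_i(0)<-R]+\bbP\Big[\max_{[0,L]}\bar\lambda_{N+1}>-R^2\Big]+\frac{9C'L}{\log R}.
\]
Let $N\to\infty$ and then $R\to\infty$. Since $m_i^N(L)$ increases with $N$, it tends to $1$ almost surely.
\end{proof}

\begin{proof}[Proof of Lemmas \ref{LemU} and \ref{LemStable}]
The first statement of Lemma \ref{LemU} is contained in Lemma \ref{LemAiry}. By (\ref{trunc}) and Lemma \ref{LemAiry}, $U_i^N(x)$ converges in $L^2$, and
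\begin{equation}\label{tail}
\bbE_G\|U_i(x)-U_i^N(x)\|^2=1-m_i^N(x)\to0.
\end{equation}

Consider now the setting of Lemma \ref{LemStable}. We mark the objects built from $\lambda^{(n)}$ by the index $(n)$. Every subsequence has a further subsequence along which the integral in (\ref{L1}) tends to zero almost surely, and it is enough to work along this one. Each $\sigma_{ij}^{(n)}$ converges uniformly to $\sigma_{ij}$. The function $\phi$ in (\ref{phi}) is Lipschitz on compact subsets of $[0,1)$ and vanishes at $0$. Hence $q_i^{(n)}\to q_i$ in $L^1[-L,L]$.

Fix $N$ and let $D(x)=\sum_{i\le N}\bbE_G\|U_i^{(n),N}(x)-U_i^N(x)\|^2$. Since $m_i^N\le1$ and $m_i^{(n),N}\le1$, It\^o's formula gives
\[
D'\le CD+C\sum_{i,j\le N}|\sigma_{ij}^{(n)}-\sigma_{ij}|^2+C\sum_{i\le N}|q_i^{(n)}-q_i|,
\]
where $C$ depends on $N$ and $\lambda$, but not on $n$. By Gronwall's lemma $D(x)\to0$. In particular, $m_i^{(n),N}(x)\to m_i^N(x)$. The flow $U^{(n)}$ is unitary, so (\ref{trunc}) with $N'=d_n$ gives
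\[
\bbE_G\|U_i^{(n)}(x)-U_i^{(n),N}(x)\|^2=1-m_i^{(n),N}(x).
\]
Together with (\ref{tail}) and the triangle inequality, we obtain
\[
\limsup_{n\to\infty}\bbE_G\|U_i^{(n)}(x)-U_i(x)\|^2\le4(1-m_i^N(x)).
\]
The right side tends to zero as $N\to\infty$. Bounded convergence proves Lemma \ref{LemStable}.

Finally, apply this with $\lambda^{(n)}=(\lambda_1,\dots,\lambda_n)$. The $U_i(x)$ are then limits of the rows of unitary matrices, so they are orthonormal.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemPolymer}]
Let $\psi^{(m)}$ be the vector of the first $mK$ coordinates of $Mv$, and put $S_m=\|\psi^{(m)}\|^2$, $S_0=0$. Then $S_n=\langle v,Av\rangle$. Since $X$ is lower triangular, the upper left corner of $M$ of size $mK$ solves (\ref{M}) in dimension $mK$. For $k=(m'-1)K+l$ we have
\[
a_k+\tfrac12+mK-k=(m-m')K.
\]
By (\ref{dA}), the drift of $S_m$ is therefore
\[
K\sum_{m'\le m}(m-m')(S_{m'}-S_{m'-1})=K\sum_{m'<m}S_{m'}.
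\]
Its martingale part is $\int\langle\psi^{(m)},dH\,\psi^{(m)}\rangle$, where $\psi^{(m)}$ is extended by zeros. Hence $d\langle S_m,S_{m'}\rangle=S_{\min(m,m')}^2\,dy$.

Put $\hat S_m=K^{-m}S_m$. The drift and the covariations of $\hat S$ are
\[
\sum_{m'<m}K^{1+m'-m}\hat S_{m'}\qquad\text{and}\qquad K^{-|m-m'|}\hat S_{\min(m,m')}^2.
\]
As $K\to\infty$, these converge locally uniformly to the coefficients $\hat S_{m-1}$ and $1(m=m')\hat S_m^2$ of (\ref{OY}). They obey the usual linear growth bounds uniformly in $K$. Also, $S_m(0)$ has the Gamma distribution with parameter $mK$, so $\hat S_m(0)\to1(m=1)$ in every $L^p$. Thus the laws of $\hat S$ are tight, and each limit point solves the martingale problem for (\ref{OY}), which is well posed. The means solve linear differential equations whose coefficients and initial values converge, so they converge too.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemSpectral}]
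First let $a=a^\circ$. By (\ref{dA}), $dA=M^*dH\,M=A^{1/2}d\tilde H\,A^{1/2}$, where $\tilde H$ is again a Hermitian Brownian motion. This equation has smooth coefficients on the positive matrices, so its solution is unique in law. Hence the path $A$ has the same law as $V^*AV$ for each unitary $V$. By section \ref{secKnown}, the eigenvalues $\ell_i=e^{\mu_i}$ are such that $\mu$ has the law of $\mu^{a^\circ}$. In particular, they are distinct for $y>0$.

Let $w_i$ be orthonormal eigenvectors, for $y\ge y_0-L$. The vectors $\ell_i^{-1/2}Mw_i$ are orthonormal. Therefore $w_i^*\,dA\,w_j=\sqrt{\ell_i\ell_j}\,dG_{ij}$, where $G$ is a Hermitian Brownian motion. Second order perturbation theory and It\^o's formula, as in \cite{NRW}, show that with a suitable choice of phases
\begin{align*}
d\ell_i&=\ell_i\,dG_{ii}+\sum_{j\ne i}\frac{\ell_i\ell_j}{\ell_i-\ell_j}\,dy,\\
dw_i&=\sum_{j\ne i}\frac{\sqrt{\ell_i\ell_j}}{\ell_i-\ell_j}\,w_j\,dG_{ji}-\frac12\sum_{j\ne i}\frac{\ell_i\ell_j}{(\ell_i-\ell_j)^2}\,w_i\,dy.
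\end{align*}
The first system has a pathwise unique solution and is driven by the diagonal of $G$. So the off-diagonal entries of $G$ are independent of the whole path $\mu$. Note that $\sqrt{\ell_i\ell_j}/(\ell_i-\ell_j)=\sigma_{ij}$, if $\sigma_{ij}$ is formed from the lines $\mu$. Hence the vector $\mathbf v=(w_i^*v)_i$ solves $d\mathbf v=\circ\,d\Xi\,\mathbf v$, with $d\Xi=(\sigma_{ij}dG_{ij})$, and
\[
\langle v,Av\rangle=\sum_ie^{\mu_i}|\mathbf v_i|^2.
\]
Since $v$ is independent of $A$, the vector $\mathbf v(y_0)$ is a standard Gaussian, independent of $\mu$ and $G$. Given $\mu$, the coefficients of the Stratonovich equation are deterministic. So it can be solved from $y_0$ in both directions. To the left it is driven by $G(y_0-\cdot)-G(y_0)$, which is independent of the noise to the right. This proves the Lemma for $a=a^\circ$.

For general $a$, put $Y=y_0+L$. Changing $a^\circ$ to $a$ adds the drift $a_k-a_k^\circ$ to $H_{kk}$. By the Cameron--Martin formula, the law of $A$ on $[0,Y]$ is multiplied by
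\[
\pi_a(A(Y))\,e^{-Y(|a|^2-|a^\circ|^2)/2}.
\]
The pair of processes $(\mu,\langle v,Av\rangle)$ is unchanged when $(A,v)$ is replaced by $(V^*AV,V^*v)$. For $a=a^\circ$ this map preserves the law of $(A,v)$. To find the law of the pair, we may therefore average the density over $V$. By (\ref{GN}), the average is
\[
\frac{h_a(\mu(Y))\,e^{-Y|a|^2/2}}{h_{a^\circ}(\mu(Y))\,e^{-Y|a^\circ|^2/2}}.
\]
This is the density of the law of $\mu^a$ with respect to that of $\mu^{a^\circ}$. It depends only on $\mu$, so the conditional law of $\langle v,Av\rangle$ given $\mu$ is the same as before.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemEdge}]
We have $\bbE\sum_ie^{\mu_i^a(y)}=\bbE\operatorname{tr}A(y)=\bbE\langle v,A(y)v\rangle$. So the statement about the mean follows from Lemma \ref{LemPolymer} and the remark after (\ref{Nica}), if $K_n$ grows fast enough.

Let $\theta>-\frac12$ be the solution of $\sum_k(\theta-a_k)^{-2}=y_n$, and put
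\[
b_k=\theta-a_k,\qquad u_n=y_n\theta+\sum_kb_k^{-1}.
\]
The $b_k$ are the numbers $\theta+l+\frac12$, $0\le l<K$, each repeated $n$ times. Let $\Psi$ be the digamma function. For fixed $n$ and $K\to\infty$, $\theta$ tends to the solution $\theta_n$ of $n\Psi'(\theta_n+\frac12)=y_n$, and
\[
\sum_kb_k^{-3}\to-\frac n2\Psi''(\theta_n+\tfrac12),\qquad u_n-n\log K\to y_n\theta_n-n\Psi(\theta_n+\tfrac12).
\]
We use the expansion $\Psi(\theta+\frac12)=\log\theta+1/(24\theta^2)+O(\theta^{-4})$ and its derivatives. It gives $\theta_n=\sqrt{n/t}+O(n^{-1/2})$. The function $y_n\theta-n\log\theta$ has a critical point at $\sqrt{n/t}$, where it equals $\log C_n(0)$. Hence, if $K_n$ grows fast enough,
\begin{equation}\label{constants}
\min_kb_k\to\infty,\qquad\sum_kb_k^{-3}\to\frac t2,\qquad u_n+\theta x-n\log K_n-\log C_n(x)\to-\frac t{24},
\end{equation}
locally uniformly in $x$. It remains to show that the lines $\mu_i^a(y_n+x)-u_n-\theta x$ converge to $\lambda$.

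In (\ref{kernel}), put $y=y_n+x$, $u=u_n+\theta x+r$ and $z=\theta+\zeta$. Do the same for the primed variables, with $w=\theta+\omega$. After a conjugation, the kernel becomes (\ref{Airykernel}) with $t\zeta^3/6$ and $t\omega^3/6$ replaced by $\Phi_n(\zeta)$ and $\Phi_n(\omega)$, where
\[
\Phi_n(\zeta)=\sum_k\Phi(\zeta/b_k),\qquad\Phi(z)=\log(1+z)-z+\frac{z^2}2.
\]
By (\ref{constants}), $\Phi_n(\zeta)\to t\zeta^3/6$ locally uniformly.

Outside the unit disc, we deform the $\zeta$-contour to the rays $\arg\zeta=\pm\pi/3$ and the $\omega$-contour to the rays $\arg\omega=\pm4\pi/5$. Inside the disc we join each pair of rays by a chord. The Gaussian factors in (\ref{kernel}) justify the deformation. Now
\[
\frac d{d\varrho}\re\Phi(\varrho e^{\mathrm i\beta})=\varrho^2\,\frac{\cos3\beta+\varrho\cos2\beta}{|1+\varrho e^{\mathrm i\beta}|^2}.
\]
Both cosines are negative for $\beta=\pi/3$, and both are positive for $\beta=4\pi/5$. Thus $-\re\Phi_n$ on the first pair of rays, and $\re\Phi_n$ on the second, are at least
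\[
c\sum_k\frac{\varrho^3}{b_k^2(b_k+\varrho)}\ge c'\varrho^2\min\big(\varrho,\min_kb_k\big).
\]
For large $n$ and $\varrho$ this dominates the linear and quadratic terms in the exponents. By dominated convergence, the kernel converges to (\ref{Airykernel}), locally uniformly in $r,r'$.

The point processes at finitely many values of $x$ therefore converge vaguely in distribution. The bound on $\bbE\sum_ie^{\lambda_i^{(n)}(x)}$ prevents points from escaping to $+\infty$. Hence the ordered lines converge in finite-dimensional distributions. The Brownian Gibbs property is preserved when an affine function is subtracted, so (i) completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemTop}]
Let $\delta=\min_{|s|\le R}(\fA_1-\fA_2)>0$ and $C_0=\max_{|s|\le R}\sum_{j\ge2}e^{\fA_j-\fA_1}$. The latter is finite by Lemma \ref{LemU} with $t=2$. For $\gamma\ge1$ and $|x|\le2\gamma^2R$, we have by (\ref{phi})
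\[
\sum_{j\ge2}e^{\lambda_j(x)-\lambda_1(x)}\le C_0e^{-(\gamma-1)\delta},\qquad q_1(x)\le\frac{C_0e^{-(\gamma-1)\delta}}{(1-e^{-\delta})^2}.
\]
The first bound controls the terms with $i\ge2$ in (\ref{Z}). For the first term, let $x\ge0$. Taking expectations in the truncated equations gives $\bbE_GU_{11}(x)=\exp(-\frac12\int_0^xq_1)$. Since $\|U_1(x)\|=1$,
\[
\bbE\big[\,|v_1(x)-v_1|^2\,\big|\,\fA\big]=2-2\,\bbE_GU_{11}(x)\le\int_0^xq_1.
\]
By the Cauchy--Schwarz inequality, the conditional mean of $\big||v_1(x)|^2-|v_1|^2\big|$ is at most $2(\int_0^xq_1)^{1/2}\le C\gamma e^{-\gamma\delta/2}$. Negative $x$ are handled in the same way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemBessel}]
The variable $J_T^R$ is a function of the increments of $f_1+g_1$ on $[-R,R]$. We may replace $\varphi$ by its conditional expectation given these increments. By (iii), they are absolutely continuous with respect to a Brownian motion $b$ of variance $4$. So it is enough to prove the statement with $b$ in place of $f_1+g_1$, for an arbitrary integrable function $\varphi$ of $b$.

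Condition on the point $s^*$ where $b$ is maximal, and let $l_\pm=R\mp s^*$. By \cite{De}, the processes $\frac12(b(s^*)-b(s^*\pm s))$, $0\le s\le l_\pm$, are independent Brownian meanders. By \cite{Im}, their laws are absolutely continuous with respect to three-dimensional Bessel processes. Absorbing the densities in $\varphi$, we may take them to be independent Bessel processes $\mathcal R_\pm$. Then
\[
J_T^R=\sum_\pm\int_0^{2\Gamma^2l_\pm}e^{-\sqrt2\,\mathcal R_\pm^\Gamma(x)}\,dx,\qquad\mathcal R^\Gamma_\pm(x)=\sqrt2\,\Gamma\,\mathcal R_\pm(x/2\Gamma^2),
\]
and the $\mathcal R^\Gamma_\pm$ are again Bessel processes.

Since $J<\infty$, the part of the integrals with $x>x_0$ tends to zero in probability as $x_0\to\infty$, uniformly in $\Gamma$. The part with $x\le x_0$ has a law that does not depend on $\Gamma$, once $\Gamma$ is large. It is measurable with respect to the $\sigma$-algebra $\mathcal F_\epsilon$ generated by $\mathcal R_\pm$ on $[0,\epsilon]$, where $\epsilon=x_0/2\Gamma^2$. By Blumenthal's zero-one law and backward martingale convergence, $\bbE[\varphi\,|\,\mathcal F_\epsilon]\to\bbE\varphi$ in $L^1$. Let $\Gamma\to\infty$ and then $x_0\to\infty$.
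\end{proof}

\end{document}
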